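\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\def\qed{\hfill$\square$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pf}{\noindent{\bf Proof}\ }

\newtheorem{remark}{Remark}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Tightness at all temperatures for the maximum of the two dimensional
integer-valued Gaussian free field and related surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a class of integer-valued random surfaces over a two dimensional box,
which contains the integer-valued Gaussian free field and the solid-on-solid
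model. We prove that the maximum, centered at its mean, is tight with exponential
tails at every temperature, including the rough phase and the roughening point.
For the integer-valued Gaussian free field we also show that the maximum is
asymptotic to $2\sqrt g\log N$ whenever the scaling limit is a Gaussian free
field with covariance $-g\log|x-y|$, and in particular at high temperature.
The tightness proof uses no scaling limit. It rests on a monotonicity property
of the surface seen from its highest point, which reduces the problem to a
second moment bound for $e^{\gamma\phi_x}$ with $\gamma$ small.
\end{abstract}

\section{Introduction and main results}
Let $V:\Z\to\R$ be a potential. For a finite set $D\subset\Z^2$, let $P_D$ be
the probability measure on functions $\phi:\Z^2\to\Z$ vanishing outside $D$
given by
\begin{equation}\label{eq-model}
P_D(\phi)\propto e^{-H(\phi)},\qquad H(\phi)=\sum_{uv}V(\phi_u-\phi_v),
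\end{equation}
where the sum is over nearest neighbor edges. We normalize $V(0)=0$ and make
two assumptions.
\begin{itemize}
\item[(A1)] $V$ is even, convex and not constant, and its second difference
$V^{(2)}(n)=V(n+1)-2V(n)+V(n-1)$ is nonincreasing in $n\geq0$.
\item[(A2)] $\Psi(\theta):=\sum_{n\in\Z}e^{-V(n)+in\theta}>0$ for all real
$\theta$.
\end{itemize}
Both hold for $V(n)=\beta|n|^p$, for every $\beta>0$ and $1\leq p\leq2$; in this
case $\Psi$ is a multiple of a periodized symmetric stable density. The case $p=2$
is the integer-valued Gaussian free field (IVGFF), also called the discrete
Gaussian model, and $p=1$ is the solid-on-solid (SOS) model.

Put $\Lambda_N=[-N,N]^2\cap\Z^2$. Let $M_D=\max_{x\in D}\phi_x$ under $P_D$, and
write $M_N=M_{\Lambda_N}$. For the real-valued Gaussian free field (GFF),
Bolthausen, Deuschel and Zeitouni \cite{BDZ} proved that $M_N-EM_N$ is tight
along a subsequence, and pointed out that the phenomenon is not special to
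that field. Tightness of the full sequence was later established
for the GFF \cite{BZ} and for real-valued fields with smooth, uniformly convex
potential \cite{SWZ}. Both proofs compute $EM_N$ up to $O(1)$, which requires
precise Gaussian estimates at all scales.

The integer-valued models have a roughening transition. For large $\beta$ the
surface is flat, and its maximum is well understood \cite{CLMST,LMS}. For small
$\beta$ the IVGFF and SOS surfaces are rough, with logarithmic variance
\cite{FS}. In the rough phase, the best result on the maximum that we know of is
that of Wirth \cite{Wirth}: for the IVGFF at high temperature, $M_N$ is of order
$\log N$. Further references are collected in Section \ref{sec-bib}.
Our main result is tightness, with no restriction on the temperature.

\begin{theo}\label{theo-tight}
Assume {\rm (A1)} and {\rm (A2)}. For every integer $K\geq1$ there are constants
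$c,C>0$ such that, for all $N\geq1$ and all $D$ with
$\Lambda_N\subset D\subset\Lambda_{KN}$,
$$P_D\big(|M_D-EM_N|\geq t\big)\leq Ce^{-ct},\qquad t\geq0.$$
In particular, the sequence $\{M_N-EM_N\}_{N\geq1}$ is tight and has bounded
variance, and $|EM_{2N}-EM_N|$ is bounded.
\end{theo}

Our second result identifies the centering to leading order for the IVGFF. It
takes as input the scaling limit on the torus $\T_L=(\Z/L\Z)^2$, where the model
is defined by \eqref{eq-model} with the height of one vertex fixed at $0$.
For a function $f$ on $(\R/\Z)^2$, let $f_L$ be the function
$v\mapsto L^{-2}f(v/L)$ on $\T_L$, minus its average. We say that the model has a
\emph{GFF limit with coefficient $g>0$} if there is an integer $\ell\geq2$ such
that, for every smooth $f$ of zero mean,
\begin{equation}\label{eq-G}
\log Ee^{\langle f_L,\phi\rangle}\longrightarrow
\pi g\int f\,(-\Delta)^{-1}f\qquad\mbox{as }L=\ell^n\to\infty.
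\end{equation}
By Theorem 1.1 of Bauerschmidt, Park and Rodriguez \cite{BPR}, this holds for
$V(n)=\beta n^2$ and all sufficiently small $\beta$, with
$g=1/(4\pi\beta)+O(e^{-c/\beta})$.

\begin{theo}\label{theo-lln}
Let $V(n)=\beta n^2$, and suppose that the model has a GFF limit with coefficient
$g>0$, as is the case for all sufficiently small $\beta$. Then
$$\lim_{N\to\infty}\frac{EM_N}{\log N}=2\sqrt g,$$
and $M_N/\log N\to2\sqrt g$ in probability.
\end{theo}

The rest of the rough phase is discussed in Remarks \ref{rem-order} and
\ref{rem-crit}. We do not determine the second order term of $EM_N$, or a limit
law for $M_N-EM_N$.

\section{Preliminary considerations}\label{sec-prelim}
We look at the surface from the point $x$ where its maximum is attained. The
depth $\phi_x-\phi$ is a surface above a hard wall, and the maximum is its
boundary height. Monotonicity then bounds the tail of the maximum in terms of
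the measure tilted by $e^{\gamma\phi_x}$, for any $\gamma>0$. Since $\gamma$ may
be small, a crude bound on the correlation of $e^{\gamma\phi_x}$ and
$e^{\gamma\phi_y}$ will show that the tilt does not move the maximum. We obtain
that bound by lowering a cluster of high points as a rigid body.

We assume (A1) and (A2) throughout. We write $|x-y|$ for the $\ell^\infty$
distance, and $c,C$ for positive constants that do not depend on the size of the
system.

\subsection{The basic cluster structure}
Formula \eqref{eq-model} defines $P_D$ on any finite connected graph $(\cV,\cE)$,
multiple edges allowed, for any $D\subsetneq\cV$. Merging $D^c$ into one vertex
$\partial$ does not change $P_D$.

A positive weight $\mu$ on $\Z^{\cV}$ or $\Z_+^{\cV}$ satisfies the \emph{lattice
condition} if $\mu(a\vee b)\mu(a\wedge b)\geq\mu(a)\mu(b)$. Factors depending on
a single coordinate do not affect this condition. We use \emph{Holley's
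inequality} in the following form. Restrict each coordinate to an interval,
possibly a point, so that the total mass is finite. Then the normalized measure
increases stochastically when the endpoints of the intervals are raised, and
decreases when the weight is multiplied by a nonincreasing function of one
coordinate.

The weight $e^{-H}$ satisfies the lattice condition because $V$ is convex. The
next lemma is due to Lammers and Ott \cite{LO}; we include the short proof.

\begin{lemma}\label{lem-abs}
The weight $\mu(a)=\sum_{\phi:|\phi|=a}e^{-H(\phi)}$ on $\Z_+^{\cV}$ satisfies the
lattice condition.
\end{lemma}
\pf For $k,l\geq0$ set $U(k,l)=(V(k+l)+V(k-l))/2$ and
$J(k,l)=(V(k+l)-V(k-l))/2$. Then
$$\mu(a)=2^{-\#\{v:a_v=0\}}\,e^{-\sum_{uv}U(a_u,a_v)}
\sum_{\sigma\in\{\pm1\}^{\cV}}e^{\sum_{uv}J(a_u,a_v)\sigma_u\sigma_v}.$$
We must show that the mixed differences of $\log\mu$ in two distinct coordinates
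are nonnegative. The mixed differences of $V(k+l)$ and $V(k-l)$ are
$V^{(2)}(k+l+1)$ and $-V^{(2)}(|k-l|)$. By (A1), those of $-U$ and $J$ are
nonnegative, and $J$ is nonnegative and nondecreasing. By Griffiths'
inequalities, the logarithm of the Ising partition function has nonnegative first
and second derivatives in the couplings. Its composition with $J$ therefore has
nonnegative mixed differences. \qed

Given $\phi$ and a level $h\in\Z$, put $\eta=\phi-h$. Define a bond configuration
$\omega_h$ by opening the edges $uv$ independently, with probabilities
\begin{equation}\label{eq-open}
1-\exp\big(V(\eta_u-\eta_v)-V(|\eta_u|+|\eta_v|)\big).
\end{equation}
An edge can be open only if $\eta_u\eta_v>0$. In the joint weight of
$(\phi,\omega_h)$, a closed edge contributes $e^{-V(|\eta_u|+|\eta_v|)}$,
whatever the signs of $\eta_u,\eta_v$. For $T\subset\cV$, let $\cC_h(T)\supset T$
be the set of vertices joined to $T$ by open paths of $\omega_h$.

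Call $q(\phi)=\prod_vq_v(|\phi_v|)$ a \emph{confinement} if every $q_v$ is
positive and nonincreasing. Let $P_D^q$ be the probability measure proportional
to $qP_D$.

\begin{lemma}\label{lem-cluster}
{\rm (i)} If $D'\subset D$ and $q$ is a confinement, then $(|\phi|,\omega_0)$ is
stochastically smaller under $P^q_{D'}$ than under $P_D$. Moreover,
$E^q_{D'}e^{\langle f,\phi\rangle}\leq E_De^{\langle f,\phi\rangle}$ for all
$f\geq0$.

{\rm (ii)} Let $T\subset S\subset\cV$, let $a\in\Z^S$, and let $\eta\in\Z^{\cV}$
vanish on $S$. The total weight of the pairs $(\phi,\omega_h)$ with $\cC_h(T)=S$,
$\phi=h+a$ on $S$ and $\phi=h+\eta$ off $S$ equals
$$I\,q(\eta)\,e^{-H(\eta)},$$
where the number $I$ and the confinement $q$ depend only on $T,S,a$.
\end{lemma}
\pf (i) The comparison of $|\phi|$ follows from Lemma \ref{lem-abs} and Holley's
inequality. Given $|\phi|=a$, the law of $\omega_0$ is the random-cluster measure
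with weight
\begin{equation}\label{eq-FK}
2^{\#\{\mbox{\scriptsize clusters}\}}\prod_{uv\mbox{\scriptsize\ open}}
\big(e^{2J(a_u,a_v)}-1\big),
\end{equation}
which increases stochastically with $a$. Given $(|\phi|,\omega_0)$, the signs of
the clusters are independent and uniform. The conditional mean of
$e^{\langle f,\phi\rangle}$ is thus the product over the clusters $S$ of
$\cosh(\sum_{v\in S}f_v|\phi_v|)$, which is increasing in $(|\phi|,\omega_0)$.

(ii) The edges inside $S$ give the factor $I$. The edges outside $S$ are
unconstrained, and those between $S$ and $S^c$ are closed. This gives the formula,
with
$$q(\eta)=\prod_{uv:\,u\in S,\,v\notin S}
\exp\big(V(|\eta_v|)-V(|a_u|+|\eta_v|)\big).$$
By convexity, $q$ is a confinement. \qed

\subsection{Flows and the cost of a height difference}
Orient the edges and put $\nabla\phi(uv)=\phi_u-\phi_v$. The following bound comes
from the complex translation method of McBryan and Spencer \cite{MS}.

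\begin{lemma}\label{lem-MS}
There are $s_0,A>0$, depending only on $V$, such that for every nonempty
$S\subset\cV$, every $b\in\Z^S$ and every $j:\cE\to[-s_0,s_0]$,
$$\sum_{\phi:\,\phi|_S=b}e^{-H(\phi)+\langle j,\nabla\phi\rangle}\leq
e^{A\|j\|_2^2}\sum_{\phi:\,\phi|_S=0}e^{-H(\phi)}.$$
For $V(n)=\beta n^2$ this holds for all $j:\cE\to\R$.
\end{lemma}
\pf Since $V$ grows at least linearly, (A2) implies that $\log\Psi$ is analytic
in a strip around the real axis, periodic, and real on that axis. A Taylor
expansion gives
\begin{equation}\label{eq-strip}
|\Psi(\theta-is)|\leq e^{As^2}\Psi(\theta),\qquad\theta\in\R,\ |s|\leq s_0.
\end{equation}
For $V(n)=\beta n^2$, $\Psi(\theta)$ is a multiple of
$\sum_ke^{-(\theta+2\pi k)^2/(4\beta)}$, so that \eqref{eq-strip} holds for all $s$.

The gradients of the functions vanishing on $S$ form a subgroup $\Gamma$ of
$\Z^{\cE}$, and those of the functions equal to $b$ on $S$ form a coset
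$n_0+\Gamma$. Let $d\theta$ be the Haar probability measure on the annihilator
of $\Gamma$ in $(\R/2\pi\Z)^{\cE}$. Since
$\int e^{i\langle\theta,n\rangle}d\theta={\bf 1}_{n\in\Gamma}$, the left side
in the lemma equals
$$\int e^{-i\langle\theta,n_0\rangle}\prod_e\Psi(\theta_e-ij_e)\,d\theta
\leq e^{A\|j\|_2^2}\int\prod_e\Psi(\theta_e)\,d\theta.$$
The last integral is the sum on the right side. \qed

For probability measures $\nu,\nu'$ on $\cV$, a \emph{flow} from $\nu$ to $\nu'$
is a function $j:\cE\to[-1,1]$ such that
$\langle j,\nabla\phi\rangle=\langle\nu-\nu',\phi\rangle$ for all $\phi$.
Say that a probability measure on $\Z^2$ or $\T_L$ has \emph{scale $r$} if it
gives mass at most $k/r$ to every $k\times k$ square. The uniform measure on a
set of at least $r^2$ vertices has scale $r$. A connected set of diameter at
least $r-1$ carries a measure of scale $r$: take one vertex in each of $r$
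different rows, or of $r$ different columns.

Suppose that $\nu,\nu'$ have scale $r\leq R$, and live on an $R\times R$ square
or on $\T_R$. Then there is a flow from $\nu$ to $\nu'$, inside that square or
torus, with
\begin{equation}\label{eq-flow}
\|j\|_2^2\leq C\log(2R/r).
\end{equation}
Indeed, the electrical current is acyclic, hence bounded by $1$. Its energy is
$\langle\nu-\nu',G(\nu-\nu')\rangle$, where the Green function $G$ on functions of
zero mean obeys the standard bound $|G(u,v)|\leq C\log(2R/(1+|u-v|))$. Finally,
$\sum_v\nu(v)\log_+(r/(1+|u-v|))\leq2$ for every $u$ when $\nu$ has scale $r$.

\subsection{Two basic lemmas}
The first lemma is the reduction announced above. It holds on any graph and uses
only that $V$ is even and convex.

\begin{lemma}\label{lem-key}
For every $\gamma>0$ and $t\in\Z$,
$$P_D(M_D\geq t)\leq e^{-\gamma(t-1)}\max_{x\in D}
\frac{E_De^{\gamma\phi_x}}{E_De^{\gamma(\phi_x-M_D)}}.$$
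\end{lemma}
\pf We drop the subscript $D$ and merge $D^c$ into one vertex $\partial$. Order
$D$, and let $X$ be the first vertex at which $M$ is attained. Fix $x\in D$ and put
$\chi=\phi_x-\phi$. The field $\chi$ has weight $e^{-H(\chi)}$, subject only to
$\chi_x=0$, and $\chi_\partial=\phi_x$.

Conditioning on $X=x$ imposes the constraints $\chi_v\geq b_v$ for
$v\in D\setminus\{x\}$, where $b_v=1$ if $v$ precedes $x$ and $b_v=0$ otherwise.
Now condition instead on $M-\phi_x\leq k$, for an integer $k\geq0$. Then
$\chi'=\chi+k+1$ has weight $e^{-H(\chi')}$, subject to $\chi'_x=k+1$ and to
$\chi'_v\geq1$ for $v\in D\setminus\{x\}$. By Holley's inequality, the second
field dominates the first. Comparing their values at $\partial$ gives
$$p_x:=P(M\geq t\,|\,X=x)\leq P(\phi_x+k+1\geq t\,|\,M-\phi_x\leq k).$$
Therefore
$$p_x\,P(M-\phi_x\leq k)\leq P(t-1-\phi_x\leq k).$$
This is trivially true for $k<0$ as well. Multiplying by
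$(1-e^{-\gamma})e^{-\gamma k}$ and summing over $k\in\Z$, we get
$p_xEe^{-\gamma(M-\phi_x)}\leq Ee^{-\gamma(t-1-\phi_x)}$. Since
$P(M\geq t)\leq\max_xp_x$, the lemma follows. \qed

The second lemma is a correlation bound. The one-point functions on its right
side are not estimated, which is why we never need to know the phase of the model.

\begin{lemma}\label{lem-two}
There are $\gamma\in(0,s_0/4]$ and $C$, depending only on $V$, such that for every
$D\subset\T_L$ whose complement contains a full row, and all $x,y\in D$,
$$E_De^{\gamma(\phi_x+\phi_y)}\leq C\Big(\frac{L}{1+|x-y|}\Big)^{1/2}
E_De^{\gamma\phi_x}\,E_De^{\gamma\phi_y}.$$
\end{lemma}
\pf Let $0<\gamma\leq s_0/4$ and $r=1+|x-y|$. Write $W$ for the left side and
$W_x=E_De^{\gamma\phi_x}$. These are finite by Lemma \ref{lem-MS}, and $W_x\geq1$
by symmetry. For an integer $h\geq0$, let $\cL_h$ be the event that $\phi_x>h$
and $y\in\cC_h(x)$.

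We first treat the complement of $\cL_h$. The event $\phi_x\leq h$ contributes at
most $e^{\gamma h}W_y$ to $W$. Suppose next that $\phi_x>h$ and
$\cC_h(x)=S\not\ni y$. All heights in $S$ exceed $h$, so $S\subset D$. By Lemma
\ref{lem-cluster}(ii), given $S$ and $\phi|_S$, the field
$\eta=(\phi-h){\bf 1}_{S^c}$ has weight $qe^{-H}$, subject to $\eta=0$ on $S$ and
$\eta=-h$ on $D^c$. By Holley's inequality its law is dominated by
$P^q_{D\setminus S}$. By Lemma \ref{lem-cluster}(i), the conditional mean of
$e^{\gamma\phi_y}$ is then at most $e^{\gamma h}W_y$. Altogether,
\begin{equation}\label{eq-disc}
E_D[e^{\gamma(\phi_x+\phi_y)};\cL_h^c]\leq2e^{\gamma h}W_xW_y.
\end{equation}

On $\cL_h$ we lower the cluster of $x$ by $h$. Let $S\subset D$ be a connected set
containing $x$ and $y$, and let $a\in\{1,2,\ldots\}^S$. Let $Z_h$ be the sum of
$e^{-H(\eta)}$ over all $\eta$ with $\eta=0$ on $S$ and $\eta=-h$ on $D^c$, and let
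$\langle\cdot\rangle_h$ be the corresponding average. By Lemma
\ref{lem-cluster}(ii),
$$P_D(\cC_h(x)=S,\ \phi|_S=h+a)=I'\,Z_h\,\langle q\rangle_h,$$
with $I'$ and $q$ independent of $h$.

Merge $D^c$ into one vertex $\partial$. By the symmetry $\eta\to-\eta$, the law of
$|\eta|$ under $\langle\cdot\rangle_h$ is given by the weight of Lemma
\ref{lem-abs}, with the coordinates in $S$ fixed at $0$ and the coordinate
$\partial$ fixed at $h$. It increases with $h$, so
$\langle q\rangle_h\leq\langle q\rangle_0$. Next, \eqref{eq-flow} provides a flow
$j$ from a measure on $S$ to a measure on $D^c$ with $\|j\|_2^2\leq C\log(2L/r)$.
Every $\eta$ counted in $Z_h$ has $\langle j,\nabla\eta\rangle=h$. Lemma
\ref{lem-MS}, applied to $s_0j$, thus gives $Z_h\leq e^{-s_0h}(2L/r)^{C_0}Z_0$,
with $C_0$ depending only on $V$. Summing over $S$ and $a$, we obtain
\begin{align*}
E_D[e^{\gamma(\phi_x+\phi_y)};\cL_h]
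&\leq e^{2\gamma h-s_0h}(2L/r)^{C_0}E_D[e^{\gamma(\phi_x+\phi_y)};\cL_0]\\
&\leq e^{-s_0h/2}(2L/r)^{C_0}\,W.
\end{align*}

Take $h=\lceil C_1\log(2L/r)\rceil$ with $C_1=2(C_0+1)/s_0$. The last expression
is then at most $W/2$, and \eqref{eq-disc} yields $W\leq4e^{\gamma h}W_xW_y$.
It remains to choose $\gamma\leq1/(2C_1)$. \qed

\section{Proof of Theorem \ref{theo-tight}}
For a fixed $D$ the variable $M_D$ has exponential tails, so we may assume
$N\geq3$. Put $L=20KN$ and $n=\lfloor N/3\rfloor$, and view $D$ as a subset of the
band
$$\cB=\{v\in\T_L:|v_2|\leq L/20\}.$$
We first study the band, where horizontal translations are available, and then
return to $D$. Constants in this section may depend on $K$.

\subsection{The maximum in a band}
Let $\gamma$ be as in Lemma \ref{lem-two}. For $x\in\cB$, let
$$Y_x=\frac1L\sum_{y:\,y_2=x_2}\frac{e^{\gamma\phi_y}}{E_{\cB}e^{\gamma\phi_y}}.$$
Then $E_{\cB}Y_x=1$. By Lemma \ref{lem-two}, $E_{\cB}Y_x^2\leq B$ for a constant
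$B\geq1$ depending only on $V$. Let $m$ be the least integer with
$P_{\cB}(M_{\cB}>m)\leq1/(4B)$. The Cauchy--Schwarz inequality gives
$E_{\cB}[Y_x;M_{\cB}>m]\leq1/2$. By invariance under horizontal translations,
$$\frac{E_{\cB}e^{\gamma(\phi_x-M_{\cB})}}{E_{\cB}e^{\gamma\phi_x}}
=E_{\cB}[Y_xe^{-\gamma M_{\cB}}]\geq\frac12e^{-\gamma m}.$$
Lemma \ref{lem-key} and the definition of $m$ now show that, for all integers
$t\geq0$,
\begin{equation}\label{eq-band}
P_{\cB}(M_{\cB}\geq m+t)\leq2e^{-\gamma(t-1)},\qquad
P_{\cB}(M_{\cB}\geq m)\geq\frac1{4B}.
\end{equation}

\subsection{A crossing estimate}
To transfer the second bound in \eqref{eq-band} to $D$, we need to know that
clusters at a large fixed level are small. We use Theorem 1 of
K\"ohler-Schindler and Tassion \cite{KST}, which provides an increasing
homeomorphism $\psi$ of $[0,1]$ with the following property. Consider any
positively associated bond percolation on $\Z^2$ that is invariant under the
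symmetries of $\Z^2$, and any $n\geq1$. If $[-n,n]\times[-3n,3n]$ is crossed in
the short direction with probability $p$, then it is crossed in the long
direction with probability at least $\psi(p)$.

\begin{lemma}\label{lem-cross}
For every $\epsilon>0$ there is an integer $h\geq0$, independent of $N$, such that
for all $z\in\T_L$,
$$P_{\cB}\big(\exists x\in z+\Lambda_n:\ \phi_x>h,\
\cC_h(x)\not\subset z+\Lambda_{3n}\big)\leq\epsilon.$$
\end{lemma}
\pf The band is not invariant under all lattice symmetries. We dominate its
clusters by an invariant percolation, built from all domains at once.

\medskip\noindent{\it Step 1: a simultaneous coupling.} We construct a family
$(a^\Lambda,\omega^\Lambda)$, indexed by all $\Lambda\subsetneq\T_L$, with these
properties. Each pair has the law of $(|\phi|,\omega_0)$ under $P_\Lambda$. The
pairs increase with $\Lambda$. The whole family is positively associated, and its
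law is invariant under the symmetries of the torus. It suffices to do this with
$|\phi|$ conditioned to be at most $k_0$, since the last three properties pass to
subsequential limits as $k_0\to\infty$.

For each vertex $v$ and each $0\leq k<k_0$, take independent Poisson processes of
unit intensity: \emph{down marks} on the time axis $(-\infty,0]$, and \emph{up
marks} on $(-\infty,0]\times[0,u_0]$. Here $u_0$ exceeds all the ratios that appear
below. A down mark changes $a_v$ to $k$ if $a_v=k+1$. An up mark with label $u$
changes $a_v$ to $k+1$ if $a_v=k$, $v\in\Lambda$ and
$u\leq\mu(a+{\bf 1}_v)/\mu(a)$, with $\mu$ as in Lemma \ref{lem-abs}. This dynamics
is reversible for the required law of $|\phi|$. By the lattice condition, each
update is monotone in $(a,\Lambda)$.

Start from $a=0$ at time $-t$ and let $t\to\infty$. Almost surely, some run of
consecutive down marks resets every configuration to $0$. Hence the state at time
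$0$ has a limit $a^\Lambda$, which has the required law. It increases with
$\Lambda$ and with the set of up marks, and decreases with the set of down marks.

Given $a^\Lambda$, construct $\omega^\Lambda$ in the same way from the weight
\eqref{eq-FK}, with new marks on the edges that are shared by all $\Lambda$. The
ratio for opening $uv$ is $e^{2J(a_u,a_v)}-1$ if $u,v$ are already connected, and
half of that otherwise. It increases with $a$ and with $\omega$, so
$\omega^\Lambda$ has the same monotonicity properties. Harris' inequality for
Poisson processes gives positive association, and the invariance is clear.

\medskip\noindent{\it Step 2: an invariant percolation.} For an edge $e$, let
$D_e$ be the set of vertices having at least one coordinate within distance $L/4$
of the corresponding coordinate of the midpoint of $e$. Declare $e$ open in
$\omega^*$ if it is open in $\omega^{D_e}$ and $a^{D_e}>h$ at both its endpoints.
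The periodic lift of $\omega^*$ to $\Z^2$ is invariant and positively associated.
Let $p$ be the probability that it crosses $[-n,n]\times[-3n,3n]$ in the short
direction.

For an edge with both heights above $h\geq0$, the probability \eqref{eq-open} is
no larger at level $h$ than at level $0$. The probability in the lemma is
therefore at most the probability that $z+\Lambda_n$ is joined to the complement
of $z+\Lambda_{3n}$ by a path that is open in $\omega^{\cB}$ and on which
$a^{\cB}>h$. Such a path lies in $\cB$. Each of its edges $e$ satisfies
$\cB\subset D_e$, so the path is open in $\omega^*$. It crosses, in the short
direction, one of four rectangles congruent to $[-n,n]\times[-3n,3n]$. Thus the
probability in the lemma is at most $4p$.

\medskip\noindent{\it Step 3: high circuits are unlikely.} By \cite{KST} and
positive association, with probability at least $\psi(p)^4$ there is a circuit of
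$\omega^*$ in $\Lambda_{3n}\setminus\Lambda_{n-1}$ surrounding $\Lambda_{n-1}$.
For all edges $e$ of $\Lambda_{3n}$,
$$D_e\subset D_*:=\{v:\min(|v_1|,|v_2|)\leq3L/10\}.$$
The circuit is therefore open in $\omega^{D_*}$, and $a^{D_*}>h$ on it. The sign
of its cluster is uniform. Hence, with $P_{D_*}$-probability at least
$\psi(p)^4/2$, the annulus contains a circuit around $\Lambda_{n-1}$ on which
$\phi>h$.

Condition on the outermost such circuit and on the heights on and outside it. The
field inside dominates $h$ plus a field with zero boundary values, whose law is
symmetric. So the average $\bar\phi$ over $\Lambda_{n-1}$ is at least $h$ with
conditional probability at least $1/2$. On the other hand, $D_*^c$ contains a
square of side at least $L/3$, and $L/n\leq C$. By \eqref{eq-flow} and Lemma
\ref{lem-MS}, $E_{D_*}e^{s_0\bar\phi}\leq C$. We conclude that
$$\psi(p)^4\leq4P_{D_*}(\bar\phi\geq h)\leq Ce^{-s_0h},$$
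and so $4p\leq\epsilon$ for large $h$. \qed

\subsection{Back to the box}
By Lemma \ref{lem-cluster}(i), the symmetry $\phi\to-\phi$ and \eqref{eq-band},
\begin{equation}\label{eq-right}
P_D(M_D\geq m+t)\leq P_{\cB}\big(\max_{\cB}|\phi|\geq m+t\big)
\leq4e^{-\gamma(t-1)}
\end{equation}
for all integers $t\geq0$.

We next show that, for some constants $h$ and $c_2\in(0,1)$,
\begin{equation}\label{eq-window}
P_D(M_D\geq m-h)\geq c_2.
\end{equation}
A bounded number of translates of $\Lambda_n$ cover $\T_L$. By \eqref{eq-band},
there are $z$ and a constant $c_1>0$ such that
$P_{\cB}(\max_{z+\Lambda_n}\phi\geq m)\geq c_1$. Take $h$ from Lemma
\ref{lem-cross} with $\epsilon=c_1/2$. If $m\leq h$, then \eqref{eq-window} follows
from $P_D(\phi_0\geq0)\geq1/2$.

Suppose that $m>h$. Let $T$ be the complement of $\cB\cap(z+\Lambda_{3n})$, and put
$S=\cC_h(T)$ and $\eta=(\phi-h){\bf 1}_{S^c}$. With $P_{\cB}$-probability at least
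$c_1/2$, some $x$ has $\phi_x\geq m$ and $\cC_h(x)\subset z+\Lambda_{3n}$. This
cluster also lies in $\cB$, so $x\notin S$ and $\max\eta\geq m-h$. By Lemma
\ref{lem-cluster}(ii), the law of $\eta$ given $S$ and $\phi|_S$ is $P^q_{S^c}$ for
some confinement $q$. Since $S^c\subset z+D$, Lemma \ref{lem-cluster}(i) gives
$P_D(\max|\phi|\geq m-h)\geq c_1/2$. This proves \eqref{eq-window}.

It remains to control the left tail. Let $F(t)=P_D(M_D\leq t)$ for $t\in\Z$. The
ratio $F(t)/F(t+1)$ is the probability that $\phi\leq t$ on $D$, given that
$\phi\leq t+1$ on $D$. The same conditional probability with boundary values $1$
instead of $0$ equals $F(t-1)/F(t)$, and is no larger by Holley's inequality.
Thus $\log F$ is concave. By \eqref{eq-window} and \eqref{eq-right}, there is a
constant $t_0$ such that
$$F(m-h-1)\leq1-c_2,\qquad F(m+t_0)\geq1-c_2/2.$$
By concavity, all increments of $\log F$ to the left of $m-h-1$ are at least some
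constant $c>0$. Hence $F(m-t)\leq Ce^{-ct}$.

We have shown that $P_D(|M_D-m|\geq t)\leq Ce^{-ct}$. The number $m$ does not
depend on $D$, and the case $D=\Lambda_N$ gives $|EM_N-m|\leq C$. Theorem
\ref{theo-tight} follows. \qed

\section{Proof of Theorem \ref{theo-lln}}
In this section $V(n)=\beta n^2$. For $\gamma>0$, put
$$w_\gamma(r)=E_{\Lambda_r}e^{\gamma\phi_0}.$$
This is at least $1$, and is nondecreasing in $r$ by Lemma \ref{lem-cluster}(i).
Hypothesis \eqref{eq-G} concerns only macroscopic averages. To reach single
heights, we show that rough boundary values act on $e^{\gamma\phi_x}$ essentially
through their average.

Call a family of random variables $Y$ \emph{tame} if $Ee^{k|Y|}$ is bounded over
the family, for each $k$. Sums of two tame families are tame. By H\"older's
inequality, for tame $Y$, arbitrary $X$ and $p>1$,
\begin{equation}\label{eq-holder}
c_p\big(Ee^{X/p}\big)^p\leq Ee^{X+Y}\leq C_p\big(Ee^{pX}\big)^{1/p}.
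\end{equation}
By Lemma \ref{lem-MS}, the variables $\langle\nu-\nu',\phi\rangle$ are tame when
$\nu,\nu'$ are as in \eqref{eq-flow} with $R/r$ bounded.

We also use the inequality of Regev and Stephens-Davidowitz \cite{RSD}. If $Q$ is
a positive definite quadratic form on $\R^d$ and
$\Theta(u)=\sum_{n\in\Z^d}e^{-Q(n-u)}$, then
\begin{equation}\label{eq-RSD}
\Theta(u)^2\Theta(v)^2\leq\Theta(0)^2\,\Theta(u+v)\,\Theta(u-v),\qquad
u,v\in\R^d.
\end{equation}

\subsection{An approximate Markov property}
Let the graph be either $\T_L$, or $\Lambda_N$ together with one vertex
representing its exterior. In both cases exactly one vertex is pinned at height
$0$, and we write $P$ for the law of the field. Let $r\geq1$ be an integer, and let
$x+\Lambda_{2r}$ be a square in the graph that does not contain the pinned vertex.
Let $\rho_{x,r}$ be the average of $\phi$ over the annulus
$x+(\Lambda_{2r}\setminus\Lambda_r)$, and let $\cF_{x,r}$ be generated by the
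heights outside $x+\Lambda_r$. Define $\Phi_{x,r}$ by
\begin{equation}\label{eq-Phi}
E[e^{\gamma\phi_x}\,|\,\cF_{x,r}]=w_\gamma(r)\,e^{\gamma\rho_{x,r}}\,\Phi_{x,r}.
\end{equation}
Then $\Phi_{x,r}$ is a function of the heights in the annulus. It is \emph{shift
invariant}, meaning that it is unchanged when an integer is added to all heights.

\begin{lemma}\label{lem-markov}
For each $\gamma>0$, the family $\log\Phi_{x,r}$ is tame, uniformly in $x$, $r$ and
the graph.
\end{lemma}
\pf We drop the subscripts and write $w=w_\gamma(r)$. Release the pinned vertex,
and let ${\bf m}$ be the infinite measure on $\Z^{\cV}$ with weight $e^{-H}$,
divided by the partition function of $P$. For an integer $h\geq1$, the restriction
$P^h$ of ${\bf m}$ to $\{-h\leq\rho<1-h\}$ is a probability measure. Shift
invariant functions have the same law under $P^h$ as under $P$. Let $\cL$ be the
event that $\phi_x>0$ and $\cC_0(x)\not\subset x+\Lambda_r$. We claim that
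\begin{equation}\label{eq-ab}
E^h[e^{\gamma\phi_x}{\bf 1}_{\cL^c}\,|\,\cF]\leq w,\qquad
E^h[e^{\gamma\phi_x}{\bf 1}_{\cL}]\leq Ce^{-ch^2}\,w\,E\Phi.
\end{equation}

For the first bound, condition on $S=\cC_0((x+\Lambda_r)^c)$ and on $\phi|_S$.
If $x\in S$, then $e^{\gamma\phi_x}{\bf 1}_{\cL^c}\leq1\leq w$. Otherwise, the
conditional mean of $e^{\gamma\phi_x}$ is at most $w$ by Lemma \ref{lem-cluster}.

For the second bound, work under ${\bf m}$ on the event $\cL$, and condition on
$S=\cC_0(x)$ and $\phi|_S$. Each value of this pair has finite measure, and the
remaining field has law $P^q_{S^c}$. Write $\rho=b+\xi$, where $b\geq0$ is the
contribution of the vertices of $S$. The set $S$ carries a measure of scale $r$
inside $x+\Lambda_{2r}$. Lemma \ref{lem-cluster}(i), Lemma \ref{lem-MS} and
\eqref{eq-flow} thus give $E^q_{S^c}e^{s\xi}\leq e^{Cs^2}$ for all $s\geq0$. Since
$\xi$ is symmetric, $P^q_{S^c}(|\xi|\geq t)\leq2e^{-c_0t^2}$ for some $c_0>0$.
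Using $\rho^2/2\leq b^2+\xi^2$ in the second step, we get
$$P^q_{S^c}(\rho<1-h)\leq2e^{-c_0(h-1)^2}e^{-c_0b^2}
\leq Ce^{-ch^2}E^q_{S^c}e^{-c_0\rho^2/2}.$$
Multiply by $e^{\gamma\phi_x}$ and integrate over $\cL$ against ${\bf m}$. This
gives
\begin{align*}
E^h[e^{\gamma\phi_x}{\bf 1}_{\cL}]
&\leq Ce^{-ch^2}\int e^{\gamma\phi_x-c_0\rho^2/2}\,d{\bf m}\\
&=Ce^{-ch^2}E\Big[e^{\gamma(\phi_x-\rho)}
\sum_{k\in\Z}e^{\gamma(\rho+k)-c_0(\rho+k)^2/2}\Big].
\end{align*}
The sum over $k$ is bounded and $Ee^{\gamma(\phi_x-\rho)}=wE\Phi$, so
\eqref{eq-ab} is proved.

Under $P^h$ we have $e^{-\gamma\rho}\leq e^{\gamma h}$. Hence \eqref{eq-ab} implies
that, for every shift invariant event $\mathcal{A}\in\cF$,
$$E[\Phi;\mathcal{A}]\leq e^{\gamma h}\big(P(\mathcal{A})+Ce^{-ch^2}E\Phi\big).$$
Since $E\Phi$ is finite, taking for $\mathcal{A}$ the whole space and for $h$ a
large constant gives $E\Phi\leq C$. Taking next
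$\mathcal{A}=\{\Phi>2e^{\gamma h}\}$ gives $P(\Phi>2e^{\gamma h})\leq Ce^{-ch^2}$.
This controls the upper tail of $\log\Phi$.

For the lower tail, let $Q$ be the quadratic form $H$ on the real functions
vanishing outside $x+\Lambda_r$. Define the vector $v$ by
$2Q(v,\eta)=\gamma\eta_x$ for all $\eta$, and let $u$ be the harmonic extension to
$x+\Lambda_r$ of the heights outside. Completing the square,
$$E[e^{\pm\gamma\phi_x}\,|\,\cF]
=e^{\pm\gamma u_x+Q(v)}\,\frac{\Theta(u\pm v)}{\Theta(u)},\qquad
w=e^{Q(v)}\,\frac{\Theta(v)}{\Theta(0)}.$$
Thus \eqref{eq-RSD} says that $\Phi(\phi)\Phi(-\phi)\geq1$. Since $\phi$ and
$-\phi$ have the same law, the lower tail of $\log\Phi$ is bounded by its upper
tail. \qed

\begin{lemma}\label{lem-exp}
If \eqref{eq-G} holds, then $w_\gamma(r)=r^{g\gamma^2/2+o(1)}$ as $r\to\infty$, for
every $\gamma>0$.
\end{lemma}
\pf Let $r_n=\lfloor\ell^n/10\rfloor$. Fix $k\geq1$, take $n$ large, and work on
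$\T_L$ with $L=\ell^n$, with the pinned vertex outside $\Lambda_{2r_n}$. Put
$R=r_n$ and $r=r_{n-k}$. Computing $Ee^{\gamma(\phi_0-\rho_{0,R})}$ by means of
\eqref{eq-Phi}, once with radius $R$ and once with radius $r$, we find
$$w_\gamma(R)\,E\Phi_{0,R}
=w_\gamma(r)\,E\big[e^{\gamma(\rho_{0,r}-\rho_{0,R})}\Phi_{0,r}\big].$$
Fix a smooth probability density $\zeta$ supported in $(-1/2,1/2)^2$. Let
$f(y)=\ell^{2k}\zeta(\ell^ky)-1$ for $y\in[-1/2,1/2]^2$, so that
$2\pi\int f(-\Delta)^{-1}f=k\log\ell+O(1)$.

Up to a factor tending to $1$ as $n\to\infty$, $f_L$ is the difference between a
probability measure of scale $cr$ supported in $\Lambda_{Cr}$ and the uniform
measure on $\T_L$. Hence $\rho_{0,r}-\rho_{0,R}-\langle f_L,\phi\rangle$ is tame,
uniformly in $k$ and in $n\geq n_0(k)$. By Lemma \ref{lem-markov},
\eqref{eq-holder} and \eqref{eq-G}, for every $p>1$ and all $n\geq n_1(k,p)$,
$$\frac{g\gamma^2}{2p}\,k\log\ell-C_p\leq
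\log\frac{w_\gamma(r_n)}{w_\gamma(r_{n-k})}\leq
\frac{pg\gamma^2}{2}\,k\log\ell+C_p,$$
with $C_p$ independent of $k$. Sum over the multiples $n$ of $k$ and use the
monotonicity of $w_\gamma$. The lemma follows on letting $k\to\infty$ and then
$p\downarrow1$. \qed

\subsection{The upper and lower bounds}
We now work under $P=P_{\Lambda_N}$. By Lemma \ref{lem-cluster}(i),
$Ee^{\gamma\phi_x}\leq w_\gamma(2N)$ for all $x\in\Lambda_N$. A union bound with
$\gamma=2/\sqrt g$ gives
$$P\big(M_N\geq(2\sqrt g+\epsilon)\log N\big)\leq N^{-2\epsilon/\sqrt g+o(1)}.$$
By Theorem \ref{theo-tight}, it follows that $\limsup EM_N/\log N\leq2\sqrt g$.

For the lower bound, the exponential tail in Theorem \ref{theo-tight} makes it
enough to reach the required height with probability $N^{-o(1)}$. Fix
$0<\gamma<2/\sqrt g$ and put $\lambda=g\gamma^2/2<2$. Choose $\delta\in(0,1)$ with
$(1+\delta)\lambda<2$. Let
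$$\Sigma_\gamma=\sum_{x\in\Lambda_{N/10}}e^{\gamma\phi_x}.$$
By Lemmas \ref{lem-cluster}(i) and \ref{lem-exp},
$E\Sigma_\gamma=N^{2+\lambda+o(1)}$. We claim that
\begin{equation}\label{eq-moment}
E\Sigma_\gamma^{1+\delta}\leq N^{(1+\delta)(2+\lambda)+o(1)}.
\end{equation}

We first bound the exponential moments of averages. Let $s>0$ and $p>1$. Formula
\eqref{eq-Phi} with $ps$ in place of $\gamma$, together with Lemma
\ref{lem-markov} and \eqref{eq-holder}, gives
$w_{ps}(2N)\geq c\,w_{ps}(r)(Ee^{s\rho_{x,r}})^p$. Since $p>1$ is arbitrary, Lemma
\ref{lem-exp} shows that
\begin{equation}\label{eq-avg}
Ee^{s\rho_{x,r}}\leq N^{o(1)}(N/r)^{gs^2/2},
\end{equation}
uniformly in $x\in\Lambda_{N/10}$ and $1\leq r\leq N/20$.

Fix $x\in\Lambda_{N/10}$. For $r\in\{1,2,4,\ldots\}$, let $\Sigma_{x,r}$ be the sum
of $e^{\gamma\phi_y}$ over $y\in\Lambda_{N/10}$ with $4r\leq|y-x|<8r$. This sum is
empty unless $r\leq N/20$. By subadditivity of $t\mapsto t^\delta$,
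\begin{equation}\label{eq-split}
E[e^{\gamma\phi_x}\Sigma_\gamma^\delta]\leq
\sum_{y:\,|y-x|<4}Ee^{\gamma\phi_x+\delta\gamma\phi_y}
+\sum_rE[e^{\gamma\phi_x}\Sigma_{x,r}^\delta].
\end{equation}
By H\"older's inequality, the first sum is at most
$Cw_{(1+\delta)\gamma}(2N)=N^{(1+\delta)^2\lambda+o(1)}$.

For a term of the second sum, let $\cG$ be generated by the heights in
$x+\Lambda_{2r}$. For each $y$ that appears in $\Sigma_{x,r}$ we have
$\cG\subset\cF_{y,r}$. Hence, by \eqref{eq-Phi},
$$E[\Sigma_{x,r}\,|\,\cG]=w_\gamma(r)\,e^{\gamma\rho_{x,r}}\,\Xi,\qquad
\Xi=\sum_yE\big[e^{\gamma(\rho_{y,r}-\rho_{x,r})}\Phi_{y,r}\,\big|\,\cG\big].$$
By tameness, $\|\Xi\|_{L^k}\leq C_kr^2$ for every $k$. Since $\Sigma_{x,r}$ is
$\cF_{x,r}$-measurable, we may replace $e^{\gamma\phi_x}$ by the right side of
\eqref{eq-Phi}, which is $\cG$-measurable. Jensen's inequality given $\cG$,
followed by H\"older's inequality and \eqref{eq-avg}, then gives
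\begin{align*}
E[e^{\gamma\phi_x}\Sigma_{x,r}^\delta]
&\leq w_\gamma(r)^{1+\delta}\,
E\big[e^{(1+\delta)\gamma\rho_{x,r}}\,\Phi_{x,r}\,\Xi^\delta\big]\\
&\leq N^{o(1)}\,r^{2\delta+(1+\delta)\lambda}\,(N/r)^{(1+\delta)^2\lambda}.
\end{align*}
The total exponent of $r$ is $\delta(2-(1+\delta)\lambda)>0$, so the last
expression increases with $r$. There are $O(\log N)$ values of $r$, all at most
$N$. Therefore \eqref{eq-split} is at most $N^{2\delta+(1+\delta)\lambda+o(1)}$.
Summing over $x$ proves \eqref{eq-moment}.

By \eqref{eq-moment} and the Paley--Zygmund inequality,
$P(\Sigma_\gamma\geq E\Sigma_\gamma/2)\geq N^{-o(1)}$. Let $0<\gamma'<\gamma$ and
$\epsilon>0$. Markov's inequality gives
$P(\Sigma_{\gamma'}>N^\epsilon E\Sigma_{\gamma'})\leq N^{-\epsilon}$. Since
$\Sigma_\gamma\leq e^{(\gamma-\gamma')M_N}\Sigma_{\gamma'}$, we obtain
$$P\Big(\frac{M_N}{\log N}\geq\frac{g(\gamma+\gamma')}2
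-\frac{2\epsilon}{\gamma-\gamma'}\Big)\geq N^{-o(1)}.$$
Theorem \ref{theo-tight} now forces
$$\liminf_{N\to\infty}\frac{EM_N}{\log N}\geq\frac{g(\gamma+\gamma')}2
-\frac{2\epsilon}{\gamma-\gamma'}.$$
Letting $\epsilon\to0$ and then $\gamma',\gamma\uparrow2/\sqrt g$, we conclude that
$EM_N/\log N\to2\sqrt g$. Convergence in probability follows from Theorem
\ref{theo-tight}. \qed

\begin{remark}\label{rem-order}
Without assuming \eqref{eq-G}, the maximum of the IVGFF is of order $\log N$ in the
whole rough phase, that is, whenever ${\rm Var}_{\Lambda_N}\phi_0$ is unbounded.
The upper bound follows by iterating Theorem \ref{theo-tight} with $K=2$. For the
lower bound, \eqref{eq-RSD} with $u=v$ gives $w_{2\gamma}\geq w_\gamma^4$, and hence
$\log w_\gamma(N)\geq\frac12\gamma^2{\rm Var}_{\Lambda_N}\phi_0$. For small
$\gamma$, Theorem \ref{theo-tight} gives $w_\gamma(N)\leq Ce^{\gamma EM_N}$.
Finally, Lammers \cite{Lam} proved that an unbounded variance is at least
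$c\log N$ for large $N$.
\end{remark}

\begin{remark}\label{rem-crit}
The recent preprint \cite{OAI} announces Gaussian scaling limits for the IVGFF in
the whole rough phase, threshold included, together with the universal value of
the effective temperature at the threshold. In our normalization this value is
$g=1/\pi^2$. Theorem \ref{theo-lln} applies at every temperature for which the
limit is available in the form \eqref{eq-G}; for $g=1/\pi^2$ it reads
$M_N/\log N\to2/\pi$. None of the proofs above uses \cite{OAI}.
\end{remark}

\begin{remark}
In the interior of the rough phase it is natural to expect that
$EM_N=2\sqrt g\,(\log N-\frac38\log\log N)+O(1)$, and that the fluctuations are
those of a randomly shifted Gumbel variable, rounded to an integer. Our argument
proves neither statement.
\end{remark}

\section{Some bibliographical remarks}\label{sec-bib}
For the real-valued GFF, the law of large numbers for the maximum was proved in
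\cite{BDG}. The subsequential tightness in \cite{BDZ} is based on an argument of
Dekking and Host \cite{DH}. That paper reduced full tightness to the bound
$EM_{2N}\leq EM_N+C$, which was proved in \cite{BZ}, and convergence in law followed
in \cite{BrDZ}. For smooth, uniformly convex potentials, the law of large numbers,
subsequential tightness and tightness are due to \cite{BW}, \cite{WZ} and
\cite{SWZ}, respectively. The GFF seen from a high local maximum is described as a
pinned field above a hard wall in \cite{BL}.

The roughening transition was established by Fr\"ohlich and Spencer \cite{FS},
whose method also underlies \cite{Wirth}. Potentials satisfying (A1) are called
super-Gaussian in \cite{LO,Lam}. The bond configuration \eqref{eq-open} belongs to
the circle of ideas of cluster swapping \cite{Sheff} and of sign clusters on the
metric graph \cite{Lupu}. The monotonicity in Lemma \ref{lem-cluster} is of the
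kind developed in \cite{LO,Lam}. For the real-valued GFF on a metric graph,
changing the level of a cluster has an exact cost, expressed through its capacity
\cite{DPR}. The lowering step in Lemma \ref{lem-two} is a one-sided analogue of that
identity.

Positivity of the Fourier transform is used in \cite{vEL} to bound the variance of
height functions, and \eqref{eq-RSD} was applied to the IVGFF in \cite{AHPS}.
Holley's inequality, the comparison inequalities for the random-cluster model and
monotone coupling from the past can be found in \cite{Grim}. The moment bound
\eqref{eq-moment} follows the pattern introduced by Kahane and Peyri\`ere \cite{KP}
for multiplicative cascades.

\end{document}
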